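\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\SAT}{\mathsf{SAT}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sg}{\operatorname{Sg}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\title{Polymorphisms Characterize the Pass Complexity of Streaming CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many passes a streaming algorithm needs to decide satisfiability of a
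CSP on $n$ variables. Brakensiek, Putterman, Sharma, and Velusamy showed that one-pass
space is governed by the non-redundancy of the core. This can be $n^k$ for
constraints of arity $k$, even for tractable problems such as Horn-SAT.

For every core language over a finite domain, we determine how many passes are needed
to handle all the relations it defines with a space exponent independent of the arity.
There are four cases. One pass suffices exactly when the language has an edge
polymorphism. A constant number of passes suffices exactly when it has a
Hobby--McKenzie polymorphism, and otherwise $n^{1-\varepsilon}$ passes do not suffice.
With a Taylor polymorphism, $O(n\log n)$ passes and $O(n\log^2 n)$ bits suffice.
Without one, no fixed polynomial number of passes suffices.

In particular, every CSP on the tractable side of the Bulatov--Zhuk dichotomy has a
semi-streaming algorithm with a near-linear number of passes. The algorithms are
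deterministic. The lower bounds are unconditional and allow randomization.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a finite set $\Delta$ of relations on a finite domain $D$. In the problem
$\SAT(\Delta)$, we are given constraints that apply these relations to $n$ variables,
and we must decide whether one assignment satisfies them all. A streaming algorithm
reads the constraints in an arbitrary order, possibly several times, and is charged for
its memory and its number of passes.

The one-pass problem is now understood. Sharma and Velusamy~\cite{SV26} and
Brakensiek, Putterman, Sharma, and Velusamy~\cite{BPSV26} showed that its space
complexity is the non-redundancy of the core, up to a logarithmic factor. Bandekar,
Sharma, and Velusamy~\cite{BSV26} treated Boolean streams with deletions. These
answers bear little resemblance to the time complexity of the problem. With clauses
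of length $k$, Horn-SAT and general SAT both need $\Omega(n^k)$ bits in one pass.

Multi-pass characterizations are known for exact Boolean optimization~\cite{KPSY23}
and for approximation~\cite{FMW26}. For satisfiability, extra passes can help a great
deal. Unit propagation solves Horn-SAT of any arity with $O(n)$ passes and $O(n)$ bits.
This suggests the following question.

\begin{center}
\emph{How many passes does it take to make the space exponent independent of the arity?}
\end{center}

We answer this question over every finite domain, in the usual framework of the
algebraic theory of CSPs. For a possibly infinite language $\Gamma$, let
$\langle\Gamma\rangle$ be the set of relations definable from $\Gamma$ using
conjunction, equality, and existential quantification. This set contains relations of
every arity and is determined by the polymorphisms of $\Gamma$. We call $\Gamma$
\emph{streamable in $p(n)$ passes} if there is a constant $c$ such that, for every
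finite $\Delta\subseteq\langle\Gamma\rangle$, the problem $\SAT(\Delta)$ has a
$p(n)$-pass algorithm using $O_\Delta(n^c)$ bits.

\subsection{Our Results}

The answer is given by three classical conditions on polymorphisms, recalled in
Section~\ref{sec:prelim}. Each row of the following table covers the languages that
satisfy its condition but not the condition above it.

\begin{theorem}[Informal Theorem~\ref{thm:main}, pass classification]
The number of passes needed to stream a core language is as follows.
\begin{center}\upshape
\begin{tabular}{lll}
\toprule
Polymorphism & Passes & Boolean example\\
\midrule
edge & $1$ & $2$-SAT, linear equations\\
Hobby--McKenzie & $O(1)$, but more than $1$ & positive clauses, implications, constants\\
Taylor & $O(n\log n)$, but not $n^{1-\varepsilon}$ & Horn-SAT\\
none of these & more than $n^c$, for every $c$ & $3$-SAT\\
\bottomrule
\end{tabular}
\end{center}
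\end{theorem}

The last boundary is that of the CSP dichotomy theorem~\cite{Bul17,Zhuk20}, here with no
complexity assumption. The middle boundary says that the ability to simulate Horn-SAT
is the only reason to need more than a constant number of passes. No language lies
between constantly many and almost linearly many passes.

The main work is in two upper bounds, which hold for each individual language.

\begin{theorem}[Informal Theorem~\ref{thm:hm}, constant passes]
For every $q$ there is a $k$ such that every finite language on $q$ values with a
Hobby--McKenzie polymorphism has a deterministic $k$-pass algorithm using
$O(n^{k+6}\log n)$ bits, whatever its arity.
\end{theorem}

\begin{theorem}[Informal Theorem~\ref{thm:taylor}, semi-streaming]
Every finite language with a Taylor polymorphism has a deterministic algorithm using
$O(n\log n)$ passes and $O(n\log^2n)$ bits.
\end{theorem}

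The lower bounds hold for some finite subset of $\langle\Gamma\rangle$, and cannot
hold for every NP-hard language. For instance, $1$-in-$3$-SAT is solved in one pass by
storing a basis of linear equations. As in~\cite{BPSV26}, we do not bound running time.
We also do not estimate the constant $k$.

\section{Technical overview}

Both algorithms store some of the constraints. Let $B$ be the solution set of the
stored ones. The one-pass algorithm of~\cite{SV26} discards a constraint $C$ only if it
is redundant. Our algorithms discard many nonredundant constraints, and we must show
that these cannot combine to make the instance unsatisfiable.

\subsection{Taylor languages and cutting planes}

\begin{example}
For $2$-SAT, suppose that the stored implications are acyclic, and arrange the literals
in an order in which these implications point forward. Further clauses whose
implications point forward can never create a contradictory cycle. For linear
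equations, an equation can be ignored if, after adding it, the system is consistent and
no new variable is determined by the variables before it.
\end{example}

Theorem~\ref{thm:int} shows that these two tests suffice for every Taylor language:
all constraints that pass both have a common solution in $B$. The algorithm proposes
such a solution and spends a pass looking for a violated constraint. That constraint
fails one of the tests. The second test can fail only $O(n)$ times. If the literals are
ordered by the center of gravity of the order polytope, the first can fail only
$O(n\log n)$ times.

\subsection{Hobby--McKenzie languages and retractions}

\begin{example}
Consider positive clauses of any length, implications, and constants. One pass finds
all variables that the implications and constants force to $0$. A second pass sets the
others to $1$ and checks this assignment. For Horn-SAT, forced values can activate new
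implications, which force new values, and this can repeat many times.
\end{example}

Over larger domains, several layers of constraints can activate one another. Our
algorithm does not identify these layers. It greedily stores every constraint that
changes a polynomial-size summary of $B$, and stops after $k$ passes.

Suppose it accepts wrongly. Theorem~\ref{thm:int} then gives a satisfiable subinstance
whose solutions all miss an absorbing set of values that the algorithm has not ruled
out. These solutions can be used as constants in polymorphisms of the subinstance. With
them we shrink the domains until a new value becomes absorbing at every unfixed
variable. This gives a wrong acceptance over simpler algebras, contradicting an
induction hypothesis.

\subsection{Relation to prior work}

We prove Theorem~\ref{thm:int} by descending through absorbing subuniverses and simple
quotients, following Barto and Kozik~\cite{BK14} and Zhuk~\cite{Zhuk20}. Its condition
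on implications adapts the Prague instances of~\cite{BK14}. Its condition on forks
comes from the few subpowers algorithm~\cite{BD06,BIMMVW10}. The new point is that
these two conditions together suffice for all Taylor algebras. Retraction by
polynomials is a technique of Mar\'oti that is also used in~\cite{Bul17}. Cutting
planes were used for communication protocols by Blikstad et al.~\cite{BBEMN22}, and
centroids of order polytopes were used by Kahn and Linial~\cite{KL91}.

The one-pass case is essentially a consequence of~\cite{BIMMVW10,MMM12,BPSV26}, and
our lower bounds are standard reductions. Larose and Tesson~\cite{LT09} proved
P-hardness for finite cores without a Hobby--McKenzie polymorphism. The recent
algorithms of Zhuk~\cite{Zhuk26} and Bodirsky~\cite{Bod26} for Taylor languages concern
running time and work with the whole instance in memory.

\section{Preliminaries}\label{sec:prelim}

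\subsection{Languages and algebras}

The variables are $1,\dots,n$, and $q=|D|$. We identify a constraint with the set of
assignments that satisfy it. For $X\subseteq[n]$, we write $r_X$ for the restriction of
an assignment and $\pr_XR$ for the projection of a set of assignments. A \emph{prefix}
is a set $[j]$ with $0\le j\le n$. A map $\varphi$ \emph{factors through $X$ on $R$} if
$\varphi(r)$ depends only on $r_X$ for $r\in R$.

A \emph{polymorphism} of $\Gamma$ is an operation on $D$ that preserves its relations.
The language is a \emph{core} if its unary polymorphisms are bijections. Passing to the
core does not change the streaming problem~\cite{BPSV26}. An operation is
\emph{idempotent} if $f(x,\dots,x)=x$. Let $A_\Gamma$ be the algebra of all idempotent
polymorphisms of $\Gamma$. The nonempty subuniverses of its powers are exactly the
nonempty relations definable from $\Gamma$ and constants; see~\cite{BKW17}.

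All algebras below are finite and idempotent. We write $R\le B$ for a subuniverse and
$\Sg$ for the generated subuniverse. A \emph{polynomial} is a term with constants
substituted for some variables. An algebra is \emph{polynomially complete} if every
operation on it is a polynomial. It is \emph{affine} if it has an abelian group structure
such that $x-y+z$ is a term and every term has the form $\sum_i\kappa_ix_i$ with
endomorphisms $\kappa_i$. Every nonempty subuniverse of an affine algebra is a
congruence class.

An idempotent $m$-ary operation $h$ is a \emph{Hobby--McKenzie operation} if, for each
nonempty $I\subseteq[m]$, it satisfies an identity $h(u)=h(v)$ with
$u,v\in\{x,y\}^m$, where $u_i=x$ for all $i\in I$ and $v_i=y$ for some $i\in I$. It is
a \emph{Taylor operation} if this holds whenever $|I|=1$. For $k\ge2$, a
\emph{$k$-edge operation} has arity $k+1$ and returns $x$ on a tuple in
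$\{x,y\}^{k+1}$ whenever the set of positions of $y$ is $\{1,2\}$, $\{1,3\}$, or
$\{i\}$ with $i\ge4$.

\begin{fact}\label{fact:div}
Let $A$ be a finite idempotent algebra.
\begin{enumerate}
\item $A$ has no Taylor term if and only if a subalgebra maps onto an algebra on
$\{0,1\}$ whose operations are projections (see~\cite{BBBKZ24}).
\item $A$ has no Hobby--McKenzie term if and only if a subalgebra maps onto an algebra
on $\{0,1\}$ whose operations are conjunctions of variables. If $A$ has such a term,
then so does its reduct to ternary terms \cite[Lemma~9.5, Theorem~9.8]{HM88},
\cite{Val09}.
\item $A$ has no edge term if and only if there are subuniverses
$\varnothing\ne Z\subsetneq F$ such that $F^k\setminus(F\setminus Z)^k\le A^k$ for
all $k$~\cite{BIMMVW10,MMM12}.
\end{enumerate}
\end{fact}

Thus an edge term implies a Hobby--McKenzie term, which implies a Taylor term.

\subsection{Absorption}

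A nonempty $Z\le F$ \emph{absorbs} $F$ if some term $t$ takes a value in $Z$ whenever
its arguments are in $F$ and all but at most one are in $Z$. An element $a$ is
\emph{absorbing} if $\{a\}$ absorbs the algebra. An algebra is \emph{absorption-free}
if no proper subuniverse absorbs it.

Absorption is transitive. It is preserved by surjective homomorphisms and by nonempty
preimages. Finitely many absorptions have a common witness, obtained by composing
their witnesses. Hence minimal absorbing subuniverses are absorption-free, and so are
homomorphic images of absorption-free algebras.

\begin{fact}\label{fact:taylor}
The following hold for any finite collection of algebras with a common Taylor term.
\begin{enumerate}
\item For every large prime $N$ there is a common \emph{cyclic} term, satisfying
$w(x_1,\dots,x_N)=w(x_2,\dots,x_N,x_1)$~\cite{BK12}.
\item If $A,A'$ are absorption-free and $R\le A\times A'$ is a connected bipartite
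graph on $A\sqcup A'$, then $R=A\times A'$~\cite{BK12}.
\item An absorption-free algebra with at least two elements has a nontrivial simple
quotient that is affine or polynomially complete~\cite{Zhuk20,BBBKZ24}.
\end{enumerate}
\end{fact}

On an affine algebra, a cyclic term equals $\kappa(x_1+\dots+x_N)$, where $\kappa$ is
invertible because $N\kappa$ is the identity.

\begin{observation}\label{obs:indep}
Let $W$ be an absorption-free Taylor algebra, and let $\pi:W\to W'$ and
$\varphi:W\to P$ be surjective homomorphisms with $P$ simple. Either $\varphi$ factors
through $\pi$, or $(\pi,\varphi)$ maps onto $W'\times P$.
\end{observation}

\begin{proof}
View the image as a bipartite graph. Its components induce a congruence on $P$. If this
congruence is equality, $\varphi$ factors through $\pi$. Otherwise the graph is
connected, and Fact~\ref{fact:taylor}(ii) applies.
\end{proof}

Call $T\le B$ \emph{thick} in $B$ if, whenever $F\le B$ meets $T$, every absorbing
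subuniverse of $F$ meets $T$. Preimages of thick subuniverses under homomorphisms are
thick. So are intersections. Indeed, if $F$ meets $T\cap T'$ and $Z$ absorbs $F$, then
$Z\cap T$ is nonempty and absorbs $F\cap T$, so it meets $T'$.

\subsection{Communication complexity}

A $p$-pass algorithm with $s$ bits of memory gives a two-party protocol with $2p-1$
messages of $s$ bits each. In \emph{pointer chasing}, Alice and Bob hold maps
$f_A,f_B:[M]\to[M]$. They apply them alternately $L$ times to a fixed starting point
and must output the parity of the result.

\begin{fact}\label{fact:cc}
For randomized bounded-error protocols, one-way $\mathsf{INDEX}$ on $M$ bits needs
$\Omega(M)$ bits~\cite{KNR99}, and so does set disjointness on $[M]$ with any number
of messages~\cite{KS92}. Pointer chasing with fewer than $L$ messages needs
$\Omega(M/L)-O(L\log M)$ bits~\cite{Yeh20}.
\end{fact}

\section{Intersections of Invariant Relations}

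In this section, $D_1,\dots,D_n$ are algebras with a common Taylor term, and
$B\le\prod_xD_x$ is nonempty.

For $R\le B$, a set $X\subseteq[n]$, and a variable $y$, let $\lambda_{X,y}(R)$ be the
equivalence relation on $\pr_yR$ generated by the pairs $(r_y,r'_y)$ with $r,r'\in R$
and $r_X=r'_X$. We write $\lambda_{x,y}$ when $X=\{x\}$. We say that $R$ \emph{has the
same forks as $B$} if $\lambda_{[y-1],y}(R)=\lambda_{[y-1],y}(B)$ for all $y$.

A \emph{literal} is a condition $r_x\in S$ with $S\subseteq D_x$, written $(x,S)$. We
write $\ell\Rightarrow_R\ell'$ if every tuple of $R$ that satisfies $\ell$ satisfies
$\ell'$. A \emph{weighting} of $B$ is a real function $\mu$ on literals that is
constant on the classes of $\Leftrightarrow_B$. We say that $R$ \emph{respects} $\mu$ if
\[
\ell\Rightarrow_R\ell'\quad\text{implies}\quad
\mu(\ell)<\mu(\ell')\ \text{ or }\ \ell\Leftrightarrow_B\ell'.
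\]
For example, the \emph{counting weighting} gives each literal the number of tuples of
$B$ that satisfy it. It is respected by every $R$ with the same binary projections as $B$.

\begin{theorem}[Intersection theorem]\label{thm:int}
Let $R_0,R_1,\dots,R_m\le B$ respect a common weighting of $B$, and suppose that
$R_1,\dots,R_m$ have the same forks as $B$. If $T$ is thick in $B$ and meets $R_0$, then
$T\cap R_0\cap\dots\cap R_m\ne\varnothing$.
\end{theorem}

We first replace the weighting by conditions that survive an induction.

\subsection{Patterns}

A \emph{pattern} is a sequence $X_0,R^1,X_1,\dots,R^k,X_k$ with $X_k=X_0$. The
\emph{ports} $X_j$ are sets of variables, and the two relations on either side of a
port, read cyclically, have the same projection onto it. A \emph{walk} consists of
tuples $r^j\in R^j$ such that $r^j$ and $r^{j+1}$ agree on $X_j$ for $1\le j<k$. The
\emph{relation of the pattern} is the set $\rho$ of pairs $(r^1_{X_0},r^k_{X_0})$ over
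all walks. A pattern is \emph{simple} if each port is a single variable.

The relation $\rho$ is \emph{subdirect} on $\pr_{X_0}R^1$, meaning that every element
has a predecessor and a successor. Let $\rho^\omega$ be its unique idempotent power
under composition. By finiteness, every element has a $\rho^\omega$-predecessor and a
$\rho^\omega$-successor that are \emph{loops}, that is, elements $l$ with
$(l,l)\in\rho^\omega$. We call $\rho$, and its pattern, \emph{reversible} if
$\rho^\omega$ is an equivalence relation.

The \emph{back-and-forth} patterns $y,R,X,R,y$ and $X,R,y,R,X$ have reflexive symmetric
relations, so they are reversible. For the first, $\rho^\omega=\lambda_{X,y}(R)$.

\begin{lemma}\label{lem:abc}
The hypotheses of Theorem~\ref{thm:int} imply the following.
\begin{enumerate}[label=(\alph*)]
\item $\pr_yR_i=\pr_yB$ and $\lambda_{x,y}(R_i)=\lambda_{x,y}(B)$ for all $i\ge0$ and
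all $x,y$.
\item $R_i$ has the same forks as $B$ for all $i\ge1$.
\item Every simple pattern over $R_0,\dots,R_m$ is reversible.
\end{enumerate}
\end{lemma}

\begin{proof}
In a cycle of implications, each valid in some $R_i$, the weight cannot increase. So
all literals on the cycle are equivalent in $B$.

The literals $(y,\pr_yR_i)$ and $(y,D_y)$ are equivalent in $R_i$, hence in $B$. If $S$
is a class of $\lambda_{x,y}(R_i)$, then $(y,S)$ is equivalent in $R_i$ to a literal on
$x$. The same holds in $B$, so $S$ is a union of classes of $\lambda_{x,y}(B)$. This
proves (a), and (b) is assumed.

For (c), let $(a,b)\in\rho^\omega=\rho^N$. Choose a loop $l$ with
$(b,l)\in\rho^\omega$, and let $S$ be the set of $\rho^\omega$-successors of $l$. The
image of $S$ under $\rho^N$ is $S$. Its successive images along $N$ copies of the
pattern therefore form a cycle of implications, and all of them are equivalences in
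$B$. So a walk that ends in $S$ also starts in $S$. Since $(a,l)\in\rho^\omega$ and
$l\in S$, we get $a\in S$, and hence $(b,a)\in\rho^\omega$. Thus $\rho^\omega$ is
symmetric, transitive, and subdirect.
\end{proof}

\begin{lemma}\label{lem:abs}
Let $\rho\le A^2$ be reversible. If $\rho'$ absorbs $\rho$ and is subdirect on
$A'\subseteq A$, then $(\rho')^\omega=\rho^\omega\cap(A')^2$.
\end{lemma}

\begin{proof}
The relation $\eta=(\rho')^\omega$ absorbs $\theta=\rho^\omega$ by the same term $t$.
Let $l,l'$ be loops of $\eta$ with $(l,l')\in\theta$. Changing the arguments of $t$
from $l$ to $l'$ one at a time gives an $\eta$-path, so $(l,l')\in\eta$. For any
$(a,b)\in\theta\cap(A')^2$, choose loops with $(a,l),(l',b)\in\eta$. Then
$(l,l')\in\theta$, and so $(a,b)\in\eta$.
\end{proof}

\subsection{Simple quotients}

We need one lemma for each kind of quotient in Fact~\ref{fact:taylor}(iii). The first is
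a standard minimal-set argument from~\cite{HM88}.

\begin{lemma}\label{lem:pc}
Let $\varphi$ be a homomorphism from $W$ onto a polynomially complete algebra $P$. If
congruences $\alpha,\alpha'$ of $W$ satisfy $\alpha\cap\alpha'\subseteq\ker\varphi$, then
one of them is contained in $\ker\varphi$.
\end{lemma}

\begin{proof}
Suppose neither is. Fix distinct $0,1\in P$ and put $W_i=\varphi^{-1}(i)$. Applying
unary polynomials, we find pairs $(a,b)\in\alpha$ and $(a',b')\in\alpha'$ in
$W_0\times W_1$. Call a unary polynomial \emph{faithful} if it preserves $W_0$ and
$W_1$. Choose a faithful $f$ for which $U=f(W_0\cup W_1)$ is smallest. Then every
faithful polynomial is injective on $U$.

Lift the operation $\wedge$ on $\{0,1\}$ to a polynomial of $W$, and let $g$ be its
composition with $f$. For $y\in U\cap W_1$, the map $g(\cdot,y)$ permutes $U$. After
iterating $g$ in its first argument, we may assume that $g(x,y)=x$ for $x\in U$ and
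$y\in U\cap W_1$. Now, for $x\in U\cap W_1$, the map $g(x,\cdot)$ is faithful and
constant on $U\cap W_1$. Hence $|U\cap W_1|=1$. Using $\vee$ instead gives
$|U\cap W_0|=1$. So $(f(a),f(b))=(f(a'),f(b'))$ lies in $\alpha\cap\alpha'$ but not in
$\ker\varphi$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:aff}
Let $R\le B$ have the same unary projections as $B$, and let $\varphi:B\to P$ be a
homomorphism to an affine algebra.
\begin{enumerate}
\item If $\varphi$ factors through $X\cup\{y\}$ on $R$, there is a homomorphism
$\delta:\lambda_{X,y}(R)\to P$ such that $\delta(a,c)=\delta(a,b)+\delta(b,c)$, and
$\delta(r_y,r'_y)=\varphi(r')-\varphi(r)$ for all $r,r'\in R$ with $r_X=r'_X$.
\item If $R$ has the same forks as $B$, and $\varphi$ factors through a prefix on $R$,
then it does so on $B$. In particular, if $\varphi$ is constant on $R$, it is constant.
\item Suppose that $\lambda_{x,y}(R)=\lambda_{x,y}(B)$, and that every homomorphism
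$B\to P$ that is constant on $R$ is constant. If $\varphi$ factors through $\{x,y\}$ on
$R$, then it does so on $B$. Here $x=y$ is allowed.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The triples $(r_y,r'_y,\varphi(r')-\varphi(r))$ with $r_X=r'_X$ form a subuniverse
$\Theta$. View them as labeled edges. Every vertex has a loop, all loops have label
$0$, and reversing an edge negates its label. Pad a closed path with loops to a large
prime length, and apply a cyclic term to its edges. The result is a loop whose label is
$\kappa$ times the sum of the labels. So that sum is $0$. We can therefore define
$\delta(a,b)$ as the sum of the labels on any path from $a$ to $b$. Applying a term to
paths of equal length shows that $\delta$ is a homomorphism.

(ii) Suppose that $\varphi$ factors through $[y]$ on $B$ and through $[y-1]$ on $R$.
Apply (i) to $B$ with $X=[y-1]$. Since the forks agree, $\delta$ can be computed along
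edges coming from $R$, so $\delta=0$. Hence $\varphi$ factors through $[y-1]$ on $B$.
Now use downward induction from $y=n$.

(iii) Apply (i) to $R$ with $X=\{x\}$. For $r\in B$, choose $r'\in R$ with $r'_x=r_x$,
and put $\tilde\varphi(r)=\varphi(r')+\delta(r'_y,r_y)$. By (i), this does not depend on
the choice of $r'$. So $\tilde\varphi$ is a homomorphism, it factors through $\{x,y\}$,
and it agrees with $\varphi$ on $R$. The homomorphism $\varphi-\tilde\varphi$ vanishes
on $R$, and therefore on $B$.
\end{proof}

\subsection{Proof of the intersection theorem}

We show that (a), (b), and (c) imply the conclusion of Theorem~\ref{thm:int}, by
induction on $|B|+\sum_i|R_i|$. The case $|B|=1$ is immediate. We may assume that
$D_x=\pr_xB$ for all $x$. When we \emph{restrict to} $B'\le B$, we replace $R_i$ by
$R_i'=R_i\cap B'$ and $T$ by $T\cap B'$, which is thick in $B'$. Primes denote objects
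after the restriction.

\paragraph{Case 1: some $D_x$ has a proper absorbing subuniverse.}
Form a digraph on the literals $(x,S)$ such that $S$ is a proper absorbing subuniverse of
$D_x$. For each $i$ and $y$, the set $S^*=\{r_y:r\in R_i,\ r_x\in S\}$ absorbs $D_y$. If
it is proper, draw an edge from $(x,S)$ to $(y,S^*)$. Choose $(x,S)$ in a sink strongly
connected component, and restrict to $B'=\{r\in B:r_x\in S\}$.

We claim that $S^*=\pr_yR_i'$ equals $\pr_yB'$. This is clear if $S^*=D_y$. Otherwise
the edge to $(y,S^*)$ lies on a cycle. This cycle gives a simple pattern beginning with
$x,R_i,y$ whose relation $\rho$ maps $S$ onto $S$. By (c), $S$ is a union of classes of
$\rho^\omega$. If $r\in R_i$ and $r_y\in S^*$, then $r_x$ has a $\rho^\omega$-successor
in $S$, so $r_x\in S$. Thus $(x,S)$ and $(y,S^*)$ are equivalent in $R_i$. Hence $S^*$ is
a union of classes of $\lambda_{x,y}(R_i)=\lambda_{x,y}(B)$. Every tuple of $B'$ agrees
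at $x$ with a tuple of $R_i'$, and the claim follows.

The relations $B'$ and $R_i'$ absorb $B$ and $R_i$ by a common term.
Lemma~\ref{lem:abs}, applied to simple and back-and-forth patterns, shows that (a),
(b), and (c) persist. Since $T$ is thick, it meets $R_0'$. We are done by induction.

\paragraph{Case 2: all $D_x$ are absorption-free, but some $R_i$ is not.}
Replace $R_i$ by a proper absorbing subuniverse. Its unary projections do not change.
Lemma~\ref{lem:abs} and thickness again preserve all hypotheses.

\medskip
From now on, all $D_x$ and $R_i$ are absorption-free. We choose a homomorphism $\varphi$
from $B$ onto a nontrivial simple algebra $P$, as follows. Suppose first that some
homomorphism from $B$ to an affine algebra is constant on $R_0$ but not on $B$. Compose
it with a simple quotient of its image, and call this choice \emph{degenerate}.
Otherwise, take $z$ with $|D_z|>1$, take $\psi:D_z\to P$ from
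Fact~\ref{fact:taylor}(iii), and put $\varphi(r)=\psi(r_z)$.

In either situation, choose $\beta\in\varphi(R_0\cap T)$ and restrict to
$B'=\varphi^{-1}(\beta)$. Then $T$ meets $R'_0$. It remains to check (a), (b), and (c).

\paragraph{Case 3: $P$ is affine.}
Choose the zero of $P$ so that $\beta=0$, and put $d=|P|$. If the choice is degenerate,
then $R_0'=R_0\subseteq B'\subseteq B$, so (a) holds for $R_0'$. Let $R=R_i$, where
either $i\ge1$ or the choice is not degenerate. By Lemma~\ref{lem:aff}(ii) or
nondegeneracy, every homomorphism $B\to P$ that is constant on $R$ is constant. Since
$P$ is simple and affine, it follows that $\varphi(R)=P$.

If $\varphi$ factors through $y$ on $B$, then clearly $\pr_yR'=\pr_yB'$. Otherwise
Lemma~\ref{lem:aff}(iii) and Observation~\ref{obs:indep} give $\pr_yR'=D_y$. So the unary
projections agree.

Next let $X=\{x\}$, or let $X=[y-1]$ if $i\ge1$. We show that
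$\lambda_{X,y}(R')=\lambda_{X,y}(B')$. If $\varphi$ does not factor through $X\cup\{y\}$
on $R$, then $R'$ and $R$ have the same projection onto $X\cup\{y\}$, by
Observation~\ref{obs:indep}. In that case
$\lambda_{X,y}(R')=\lambda_{X,y}(B)\supseteq\lambda_{X,y}(B')$, as required.

Otherwise, by Lemma~\ref{lem:aff}, $\varphi$ factors through $X\cup\{y\}$ on $B$, and we
have a map $\delta$ for $B$. Let $(a,b)\in\lambda_{X,y}(B')$. Then $\delta(a,b)=0$ and
$(a,b)\in\lambda_{X,y}(R)$. Choose $r^0,\dots,r^{2k}\in R$ such that $r^0,r^{2k}\in R'$
have $y$-values $a,b$, and consecutive tuples agree alternately on $X$ and on $y$,
starting with $X$. The increments of $\varphi$ over the $X$-steps sum to
$\delta(a,b)=0$. Hence those over the $y$-steps also sum to $0$.

Take a cyclic term $w$ of arity $N>d(k+1)$, and place $N$ tokens on the positions
$0,\dots,2k$. Applying $w$ to the tuples under the tokens gives a tuple of $R$. It lies
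in $R'$ if the $\varphi$-values under the tokens sum to $0$. The following moves preserve
this sum and the $\lambda_{X,y}(R')$-class of the resulting $y$-value.
\begin{itemize}
\item Move $d$ tokens together from one position to the next.
\item Move one token from each of $0,2,\dots,2k-2$ simultaneously along its $X$-step, and
then move these tokens simultaneously along their $y$-steps. The net effect on the token
counts is to transfer one token from $0$ to $2k$.
\end{itemize}
Start with all tokens at $0$. Send $d$ tokens to each of $2,4,\dots,2k-2$, and apply the
second move $N\bmod d$ times. Every position before $2k$ now holds a multiple of $d$
tokens, so we can move them all to $2k$. Thus $(a,b)\in\lambda_{X,y}(R')$. This proves
(a) and (b).

For (c), take a simple pattern, repeated so that both $\rho$ and $\rho'$ are idempotent.
Let $l,l'$ be loops of $\rho'$ with $(l,l')\in\rho'$. For a cyclic term $w$ of arity
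$N\ge d$, put $u_j=w(l',\dots,l',l,\dots,l)$, with $j$ copies of $l'$. Then
$(u_j,u_{j+1})\in\rho'$. Also $(u_{j+d},u_j)\in\rho'$. To see this, apply $w$ to $d$
copies of one unrestricted walk from $l'$ to $l$, which exists by (c), and to restricted
walks from $l$ to $l$ or from $l'$ to $l'$ in the other arguments. All resulting tuples
have $\varphi$-value $0$. These two kinds of steps lead from $u_N=l'$ to $u_0=l$, so
$(l',l)\in\rho'$. Finally, given $(a,b)\in\rho'$, choose loops with
$(l,a),(b,l')\in\rho'$. The path $b,l',l,a$ shows that $\rho'$ is symmetric.

\paragraph{Case 4: $P$ is polynomially complete.}
Call $y$ \emph{tied} if $\varphi$ factors through $y$ on $B$. This means that
$\lambda_{y,z}(B)\subseteq\ker\psi$, so by (a) we may equally test it on any $R_i$. Call a
port tied if it contains a tied variable. By Lemma~\ref{lem:pc}, $\varphi$ factors
through a port on $R_i$ exactly when the port is tied. At a tied port, the restriction
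selects the values belonging to $\beta$. At an untied port, it leaves the projection
unchanged, by Observation~\ref{obs:indep}. In particular, $\pr_yR_i'=\pr_yB'$.

We claim that, for every simple or back-and-forth pattern over the $R_i$, the relation
$(\rho')^\omega$ is the restriction of $\rho^\omega$ to the new projection. This gives
(c). It also gives (a) and (b), because
$\lambda_{X,y}(R_i')\subseteq\lambda_{X,y}(B')\subseteq\lambda_{X,y}(B)$.

If all ports are tied, then $\varphi$ is constant along each walk and the claim is
immediate.

Suppose that the first port is untied. Cut the pattern into segments at its untied
ports. The walks along one segment form an algebra $W$. Since the interior ports are
tied, $\varphi$ is well defined on $W$. Let $M$ be a minimal absorbing subuniverse of
$W$. It projects onto each relation of the segment, as these are absorption-free. So
$\varphi$ does not factor through either end of the segment on $M$. By
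Lemma~\ref{lem:pc}, it does not factor through the pair of ends. By
Observation~\ref{obs:indep}, every pair of ends that occurs in $M$ occurs with
$\varphi=\beta$. Composing the segments, we see that $\rho'$ contains a subdirect
absorbing subuniverse of $\rho$. Lemma~\ref{lem:abs} proves the claim.

In the remaining case, write $\rho=\sigma\tau$, composing from left to right, where
$\sigma$ ends at an untied port. Choose $N$ so that the $N$th powers of $\sigma\tau$,
$\tau\sigma$, $\sigma'\tau'$, and $\tau'\sigma'$ are idempotent. By the previous
paragraph, $\theta=(\tau\sigma)^N=(\tau'\sigma')^N$ is an equivalence relation. Let $a,b$
be $\rho^\omega$-equivalent values in the new projection. Choose $(a,u)\in\sigma'$ and
$(v,b)\in\tau'(\sigma'\tau')^{N-1}$. The path $v,b,a,u$ shows that
$(v,u)\in(\tau\sigma)^{2N}=\theta$. Hence $(u,v)\in(\tau'\sigma')^N$, and
$(a,b)\in(\sigma'\tau')^{2N}=(\rho')^\omega$.

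This proves the claim and completes the proof of Theorem~\ref{thm:int}. \qed

\section{Taylor Languages}

\begin{theorem}[Semi-streaming]\label{thm:taylor}
If a finite language $\Delta$ has a Taylor polymorphism, then $\SAT(\Delta)$ has a
deterministic algorithm using $O_q(n\log n)$ passes and $O_\Delta(n\log^2n)$ bits. It
returns a solution if one exists.
\end{theorem}

\begin{proof}
Let $B\le A_\Delta^n$ be the solution set of the stored constraints. Implication
partially orders the classes of $\Leftrightarrow_B$. Let $\mu(\ell)$ be the average
position of the class of $\ell$ over all linear extensions of this order. Then $\mu$ is a
weighting that $B$ respects.

Call a $\Delta$-constraint $C$, whether or not it is in the stream, \emph{harmless} if
$B\cap C$ respects $\mu$ and has the same forks as $B$. By Theorem~\ref{thm:int} with
$R_0=T=B$, some $r\in B$ satisfies every harmless constraint. The algorithm finds such an
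$r$ and makes one pass to look for a constraint that $r$ violates. If there is none, it
returns $r$. Otherwise it stores one such constraint. It rejects if $B$ becomes empty,
and repeats if not.

We bound the number of passes. There are $N=2^qn$ literals, so the number of linear
extensions is at most $N!$. This number never increases: a linear extension of the new
order determines one of the old order, injectively, by listing the old classes inside
each new class in a fixed compatible order.

A stored constraint is not harmless, so one of three things happens.
\begin{enumerate}
\item Some relation $\lambda_{[y-1],y}(B)$ loses a pair. This happens at most $q^2n$ times.
\item Two classes of literals merge. This happens at most $N$ times.
\item No classes merge, and a new implication $\ell\Rightarrow\ell'$ appears between
different classes with $\mu(\ell)\ge\mu(\ell')$.
\end{enumerate}
In the last case, consider the polytope of order-preserving maps $\nu$ from the classes
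to $[0,1]$. It is a union of simplices of equal volume, one for each linear extension,
and its centroid is a positive multiple of $\mu$. The halfspace $\nu(\ell)\ge\nu(\ell')$
contains the centroid, so it contains at least a $1/\mathrm e$ fraction of the volume by
Gr\"unbaum's theorem~\cite{Gru60}. The new implication therefore removes at least this
fraction of the linear extensions. So (iii) happens $O(N\log N)$ times.

Each pass stores one constraint of $O_\Delta(\log n)$ bits. The computations between
passes can be done by enumerating assignments, constraints, and linear orders, using
$O_\Delta(n\log n)$ further bits.
\end{proof}

\section{Hobby--McKenzie Languages}

\begin{theorem}[Constant passes]\label{thm:hm}
For every $q$ there is a $k$ with the following property. If a finite language $\Delta$
on $q$ values has a Hobby--McKenzie polymorphism, then $\SAT(\Delta)$ has a deterministic
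$k$-pass algorithm using $O_\Delta(n^{k+6}\log n)$ bits.
\end{theorem}

\subsection{The algorithm and its runs}\label{sec:runs}

A \emph{$k$-test} is a list of conditions on four assignments $r^1,\dots,r^4$. For each
pair of them it specifies a prefix on which they must agree. It also contains at most $k$
\emph{pins} $r^i_x=a$. A relation \emph{passes} the test if four of its tuples, not
necessarily distinct, meet these conditions. We call $R\le B$ \emph{$k$-dense} in $B$ if
it passes every $k$-test that $B$ passes.

The algorithm makes $k$ passes and maintains the solution set $B$ of its stored
constraints. It stores an arriving constraint $C$ exactly when $B\cap C$ is not $k$-dense
in $B$. At the end, it accepts if $B\ne\varnothing$. There are at most
$(n+1)^6(4qn+1)^k$ tests, and each stored constraint makes another one fail. This gives
the space bound. Rejection is always correct, so it remains to study acceptance.

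A \emph{$k$-run} consists of algebras $D_1,\dots,D_n$, a set $\cC$ of subuniverses of
$\prod_xD_x$, and a chain $B_0\supseteq\dots\supseteq B_L\ne\varnothing$ with $L\ge k$.
We require that each $B_t$ is an intersection of members of $\cC$. We also require that,
for all $t<L$ and $C\in\cC$, there is a subuniverse $B$ with
$B_{t+1}\subseteq B\subseteq B_t$ such that $B\cap C$ is $k$-dense in $B$. The run is
\emph{satisfiable} if $\Sol=\bigcap\cC$ is nonempty. Note that $\Sol\subseteq B_L$.

An accepting execution gives a $k$-run. Take $B_t$ to be the state after $t$ passes, and
take $B$ to be the state just after $C$ is processed in pass $t+1$.

\begin{proposition}\label{prop:run}
Let $\cF$ be a set of algebras on subsets of $D$, in a finite signature that contains a
common Hobby--McKenzie operation. There is a $k$ such that every $k$-run with all
$D_x\in\cF$ is satisfiable.
\end{proposition}

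This implies Theorem~\ref{thm:hm}. Indeed, $D$ has finitely many sets of ternary
operations, so by Fact~\ref{fact:div}(ii) finitely many Hobby--McKenzie operations cover
all the languages in that theorem.

We will transform runs in the following ways. To \emph{restrict} a run to a subuniverse
$Y$ that meets $B_L$, add $Y$ to $\cC$ and intersect all the sets $B_t$ and $B$ with $Y$.

\begin{description}
\item[Local restriction.] If $Y$ depends on at most two variables, we get a $(k-8)$-run.
Given four tuples of $B\cap Y$ that meet a test, add pins for their values on these
variables.

\item[Fixing absorbing values.] Let $Y$ fix any set of variables to absorbing elements,
with a common witness $t$ of arity $m$. We get a $(k-m)$-run. To see this, take a
$(k-m)$-test that $B\cap Y$ passes, and regard membership in $Y$ as a set of further
pins. The relation $B\cap C$ passes the test with any $m$ of these pins added. For a
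larger set of pins, omit each of $m$ of them in turn, use induction, and apply $t$ to the
$m$ resulting quadruples.

\item[Taking a window.] Keep only $B_s,\dots,B_t$, replace $D_x$ by $\pr_xB_s$, and
intersect the constraints with the new product. We get a $\min(k,t-s)$-run.

\item[Retraction.] Let $c\in\Sol$, and let $f$ be a binary term such that the map
$e(y)=f(y,c)$ satisfies $e\circ e=e$. This map acts by a map $e_x$ in each coordinate,
and it preserves every subuniverse that contains $c$. Replace $D_x$ by $e_x(D_x)$, each
basic operation $g$ by $e_x\circ g$, and each relation $R$ of the run by
$e(R)=R\cap\prod_xe_x(D_x)$. Applying $e$ to the witnesses of tests shows that we get a
$k$-run.
\end{description}

Retraction preserves idempotence and the Hobby--McKenzie identities of a basic operation.
A surviving element remains absorbing if its witness is a basic operation. We are always
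free to add terms to the signature.

\subsection{Gaps}

The intersection theorem enters through the next lemma.

\begin{lemma}\label{lem:meet}
Let $R$ be $8$-dense in $B$, and let $\varnothing\ne Q\le B$. If $\pr_EQ$ is thick in
$\pr_EB$ whenever $|E|\le2$, then $R\cap Q\ne\varnothing$.
\end{lemma}

\begin{proof}
Let $Y$ consist of the $r\in B$ with $r_E\in\pr_EQ$ whenever $|E|\le2$. Then $Y$ is thick
in $B$, contains $Q$, and has the same binary projections as $Q$.

Consider a condition on two assignments that consists of agreement on a prefix and two
pins. Suppose that two tuples of $Y$ meet it. We show that two tuples of $R\cap Y$ do too.
Let $\tilde B\le\prod_xD_x^2$ be the set of pairs from $B$ that meet the condition, and
put $\tilde R=\tilde B\cap R^2$. The binary projections of $\tilde B$, and the pairs that
generate its forks, are described by $8$-tests on $B$. So $\tilde R$ has the same binary
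projections and forks as $\tilde B$. Apply Theorem~\ref{thm:int} to $\tilde B$ with the
counting weighting, $R_0=\tilde B$, $R_1=\tilde R$, and $T=\tilde B\cap Y^2$. This gives
the required pair.

Hence $R\cap Y$ has the same binary projections and forks as $Y$. Now apply
Theorem~\ref{thm:int} to $Y$ with the counting weighting, $R_0=Q$, $R_1=R\cap Y$, and $T=Y$.
\end{proof}

A \emph{gap} in a satisfiable run consists of a set $E$ of at most two variables, a
subuniverse $F\le\prod_{x\in E}D_x$, and a subuniverse $Z$ that absorbs $F$ by a basic
operation, such that
\[
\pr_E\Sol\subseteq F\setminus Z\qquad\text{and}\qquad Z\cap\pr_EB_L\ne\varnothing.
\]
The gap is \emph{reduced} if $y\mapsto f(y,c)$ is a permutation of $\prod_xD_x$ for every
$c\in\Sol$ and every binary term $f$ with $f(Z,F)\subseteq Z$.

\begin{observation}\label{obs:reduce}
A gap can be made reduced by retractions, without changing the signature.
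\end{observation}

\begin{proof}
If $f(\cdot,c)$ is not a permutation, retract by its idempotent power $e$. Since
$c_E\in F$, the map $e$ preserves both $F$ and $Z$. So $e(F)$ and $e(Z)$ form a gap in the
new run. The domains have become smaller, so this process stops.
\end{proof}

\subsection{Creating absorbing elements}

The first lemma will let us assume that a gap has a binary witness. Its proof adapts the
essential relations and blockers of~\cite{BKa16,MMM12}.

\begin{lemma}\label{lem:binary}
Let $A$ be a Taylor algebra, let $a\in S\subseteq A$, and let $t$ be a term. Let $\Lambda$
be a set of binary terms that contains each $f_i(x,y)=t(x,\dots,x,y,x,\dots,x)$, with $y$
in position $i$, and contains $f(x,f'(x,y))$ whenever $f,f'\in\Lambda$. Suppose that
$f(\cdot,s)$ permutes $A$ for all $f\in\Lambda$ and $s\in S$. If $a$ is not absorbing,
then some $F\le A$ containing $a$ is absorbed, by a binary term, by a subuniverse disjoint
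from $S$.
\end{lemma}

\begin{proof}
Let $G_K(u)\le A^K$ be generated by the $K$ tuples with $u$ in one position and $a$
elsewhere. Call $u$ \emph{stubborn} if the constant tuple $a^K$ lies in $G_K(u)$ for no
$K$. Fix $K$ such that $a^K\in G_K(u)$ for every $u$ that is not stubborn. Idempotence
gives the following rule for such a $u$.
\begin{quote}
$(*)$ If a subuniverse of a power contains $K$ tuples, each obtained from a tuple $r$ by
changing a different entry $a$ to $u$, then it contains $r$.
\end{quote}

\emph{There is a stubborn element.} Suppose not, and put $m=K|A|$. Let
$W\le A^{[m]\times A}$ be generated by $r^1,\dots,r^m$, where $r^j(i,u)$ is $u$ if $i=j$
and is $a$ otherwise. Since $a$ is not absorbing, $W$ does not contain the all-$a$ tuple.
Take a minimal set $J$ of positions on which no tuple of $W$ is all-$a$. It meets every
$\{j\}\times A$, because of $r^j$, so $|J|\ge m$. For each position of $J$, the projection
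$\pr_JW$ contains a tuple that differs from $a$ only there. Some $K$ of these tuples have
the same exceptional value, contradicting $(*)$.

\emph{If $u$ is stubborn, so is some $v_i=f_i(a,u)$.} Let $t$ have arity $m$, and divide
$mK$ positions into $m$ blocks of size $K$. Applying $t$ shows that $G_{mK}(u)$ contains
every tuple with one entry $v_i$ in block $i$, for each $i$, and with $a$ elsewhere. If no
$v_i$ were stubborn, we could clear the blocks one at a time by $(*)$ and obtain $a^{mK}$.

By finiteness, there are now a stubborn $u$ and an $f\in\Lambda$ with $f(a,u)=u$. Let $g$
be obtained by iterating $f$ in its first argument $|A|!$ times. Then $g(a,u)=g(u,a)=u$.
So, for every $N$, the relation $G_N(u)$ contains all tuples in $\{a,u\}^N$ except $a^N$.
Put $F=\Sg(a,u)$. By idempotence, $G_N(u)$ contains every tuple in $F^N$ that has an
entry $u$.

For $Z\subseteq F$, let $H_N(Z)$ be generated by the tuples in $F^N$ with an entry in $Z$.
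Call $Z$ \emph{blocking} if $a^N\notin H_N(Z)$ for all $N$. We have shown that $\{u\}$ is
blocking. Extend it to a maximal blocking set $Z$. Clearly $a\notin Z$.

\emph{Every term $f$ has a position $i$ such that $f(x_1,\dots,x_m)\in Z$ whenever all
arguments are in $F$ and $x_i\in Z$.} Otherwise, for each $i$, choose a value
$b_i\notin Z$ of $f$ whose $i$th argument is in $Z$. By maximality,
$a^N\in H_N(Z\cup\{b_i\})$ for all $i$ once $N$ is large. Divide $mN$ positions into $m$
blocks of size $N$. The relation $H_{mN}(Z)$ contains every tuple that has an entry from
$Z\cup\{b_i\}$ in block $i$ for each $i$. Indeed, such a tuple either has an entry in $Z$,
or is obtained by applying $f$ to $m$ tuples that do. We can now replace the blocks by
$a^N$ one at a time, and obtain $a^{mN}\in H_{mN}(Z)$, a contradiction.

It follows that $Z$ is a subuniverse. For a cyclic term $w$, every position has the
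property just proved, so $Z$ absorbs $F$ by $w(x,y,\dots,y)$. Finally, suppose that
$s\in Z\cap S$, and let $i$ be the position given for $t$. Then $f_i(\cdot,s)$ maps $F$
into its proper subset $Z$, although it is a permutation of $A$. So $Z\cap S=\varnothing$.
\end{proof}

The next lemma is the only place where a Taylor operation would not suffice. A
\emph{clone} is a set of operations that contains the projections and is closed under
composition.

\begin{lemma}\label{lem:local}
Let $\cP$ be a clone on a finite set $U$, all of whose members fix an element $0$. Suppose
that $\cP$ contains the constant $0$, a Hobby--McKenzie operation $h$, and an idempotent
$g$ with $g(y,0)=g(0,y)=y$. Suppose also that each unary member is a permutation or has a
constant power. Then some idempotent member of $\cP$ witnesses that $0$ is absorbing.
\end{lemma}

\begin{proof}
We may assume that $|U|>1$. Call a unary member a \emph{unit} if it is a permutation. A
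long product of non-units has two equal initial subproducts $s=s\circ u$, where $u$ is a
non-unit. Then $s=s\circ u^j$ for all $j$, so $s$ is the constant $0$. Hence there is an
$N$ such that every product of $N$ non-units is $0$.

Call $f\in\cP$ a \emph{conjunction} if $f(y,\dots,y)$ is a unit and every map
$f(0,\dots,0,y,0,\dots,0)$ is a non-unit. Given a conjunction, compose it with the inverse
of its diagonal to make it idempotent, and then compose the result with itself in a
complete tree of depth $N$. This gives the required witness. So suppose that there is no
conjunction.

For a set $K$ of positions, let $h_K(y)$ be the value of $h$ with $y$ on $K$ and $0$
elsewhere. Let $I$ be the set of $i$ for which $h_{\{i\}}$ is a unit. If $h_K$ is a unit,
then $K$ meets $I$, since otherwise putting $0$ outside $K$ gives a conjunction. In
particular, $I\ne\varnothing$.

We prove the converse. Suppose that $i\in K\cap I$ and that $h_K$ is a non-unit. Put $y$ in
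position $i$ of $h$, put $z$ on $K\setminus\{i\}$ and $0$ elsewhere, and apply
$h_{\{i\}}^{-1}$. The result $f_0$ satisfies $f_0(y,0)=y$, and $f_0(y,y)$ is a non-unit.
Let
\[
f_1(y,z)=f_0(g(y,z),z).
\]
Then $f_1(y,0)=y$, while $f_1(y,y)$ and $f_1(0,y)$ are non-units. Choose a product $\nu$ of
as many non-units as possible such that $f_1(y,\nu(y))$ is a non-unit. The empty product
qualifies and products of $N$ or more non-units do not, so this choice is possible. Put
\[
f_2(y,z)=f_1(y,\nu(z)),\qquad f_3(y,z)=f_2(y,f_2(y,z)).
\]
The maps $f_2(y,y)$ and $f_2(0,y)$ are non-units. Hence so are $f_3(y,0)=f_2(y,y)$ and
$f_3(0,y)$. But $f_3(y,y)=f_1(y,\nu(f_2(y,y)))$ is a unit by the choice of $\nu$. So $f_3$
is a conjunction, a contradiction.

Thus $h_K$ is a unit exactly when $K$ meets $I$. Setting $x=0$ in the Hobby--McKenzie
identity for $I$ gives $h_K=h_{K'}$, where $K$ misses $I$ and $K'$ meets $I$. This is
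impossible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:run}}

The \emph{rank} of an algebra is its number of non-absorbing elements. The rank of $\cF$ is
the largest rank of a member. We use induction on this rank.

Starting from an unsatisfiable $k$-run over $\cF$, we construct an unsatisfiable $k'$-run
over a family of smaller rank, where $k'\to\infty$ as $k\to\infty$. The construction adds
at most four operations to the signature. Each is chosen from the current algebras and
their subuniverses or distinguished elements, for which there are finitely many
possibilities. So its arity can be bounded in terms of $\cF$. Hence only finitely many
families can arise, independently of $n$ and $k$. For large $k$, this contradicts the
induction hypothesis.

\paragraph{Step 1: fix absorbing values.}
Add to the signature a common witness for all absorbing elements of members of $\cF$. Choose
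$r\in B_L$ such that the set $J$ of variables at which $r$ is absorbing is maximal. Fix
these variables to their values in $r$, and shrink their domains to singletons.

If $J=[n]$, then every $B_t$ becomes $\{r\}$, and density shows that $r$ satisfies every
constraint. So $J\ne[n]$. This also settles the case of rank $0$. For $x\notin J$, no value
in $\pr_xB_L$ is now absorbing in the original $D_x$.

The remaining steps preserve the absorbing elements that survive. It therefore suffices to
reach an unsatisfiable run in which $c_x$ is absorbing for every $x$, for some tuple $c$ of
the present $B_L$. This lowers the rank at every $x\notin J$.

\paragraph{Step 2: find a gap.}
Extend the set of constraints that contain $B_L$ to a maximal satisfiable
$\cC'\subseteq\cC$. Put $Q=\bigcap\cC'\subseteq B_L$, and choose $C\in\cC\setminus\cC'$.
There is a $B$ between $B_L$ and $B_{L-1}$ in which $B\cap C$ is $8$-dense, yet $B\cap C$
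misses $Q$. By Lemma~\ref{lem:meet}, some $\pr_EQ$ with $|E|\le2$ is not thick in
$\pr_EB$. So there is an $F\le\pr_EB_{L-1}$ that meets $\pr_EQ$ and has an absorbing
subuniverse $Z$ that misses $\pr_EQ$.

Keep only the constraints in $\cC'$, discard the last set of the chain, and restrict to
$r_E\in F$. Add a witness $t$ for $Z$ to the signature. We obtain a satisfiable run with a
gap, which we reduce by Observation~\ref{obs:reduce}. Here and below, $B_L$ denotes the
last set of the current run. All solution sets from now on are subsets of $Q$.

\paragraph{Step 3: make the witness binary.}
Choose $c\in\Sol$ and put $s=\lfloor L/2\rfloor$. Suppose that $c_x$ is absorbing in
$\pr_xB_s$ for every $x$. Take the window $B_s,\dots,B_L$ and restrict to $r_E\in Z$. This
run is unsatisfiable, and we are done.

Otherwise, choose $x$ where this fails. Apply Lemma~\ref{lem:binary} with $A=\pr_xB_s$,
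$a=c_x$, $S=\pr_x\Sol$, and $\Lambda=\{f:f(Z,F)\subseteq Z\}$. Its hypotheses hold because
the gap is reduced. We get $F'\le\pr_xB_s$ containing $c_x$, and a subuniverse $Z'$ that
misses $\pr_x\Sol$ and absorbs $F'$ by a binary term $g_0$. Add $g_0$ to the signature, keep
only $B_0,\dots,B_s$, and restrict to $r_x\in F'$. Then $F'$ and $Z'$ form a gap. Reduce it.

\paragraph{Step 4: the solution is now unique.}
If a binary term $g$ witnesses the absorption in this reduced gap, then both $g(\cdot,c)$
and $g(c,\cdot)$ are permutations for every $c\in\Sol$. Let $g_1$ be obtained by iterating
$g_0$ in its first argument $q!$ times. It is again a witness, and $g_1(y,c)=y$ for all
assignments $y$ and all $c\in\Sol$. For $c,c'\in\Sol$, we get $g_1(c,c')=c=g_1(c,c)$, and
hence $c'=c$. So $\Sol=\{c\}$.

Iterating $g_1$ in its second argument $q!$ times gives a term $g$ with
$g(y,c)=g(c,y)=y$. The gap shows that $B_L\ne\{c\}$.

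\paragraph{Step 5: make this solution absorbing.}
For each $t$, consider the set of pairs $(A,c_x)$ with $x\in[n]$ and
$c_x\in A\le\pr_xB_t$, viewed as algebras with a distinguished element. These sets decrease
with $t$, and their size is bounded in terms of $\cF$. So they are constant on a window whose
length tends to infinity with $k$. Pass to this window. Each $(D_x,c_x)$ is now a subalgebra
of some $(\pr_zB_L,c_z)$, with the same distinguished element. Therefore a map
$y\mapsto f(y,c)$ that is nonconstant on $\prod_xD_x$ is also nonconstant on $B_L$.

Among the nonconstant maps $e$ of this form with $e\circ e=e$, choose one whose image $U$ is
minimal under inclusion. The identity is a candidate, since $B_L\ne\{c\}$. Let $\cP$ be the
clone on $U$ consisting of the operations $e(f(y_1,\dots,y_m,c))$, where $f$ is a term. By
minimality, each unary member is a permutation or has a constant power. The clone contains
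the constant $c$, the operation $e\circ g$, and a Hobby--McKenzie operation.
Lemma~\ref{lem:local} gives an idempotent member of $\cP$ that witnesses that $c$ is absorbing.

This operation acts coordinatewise and preserves $e(R)$ for every subuniverse $R$ containing
$c$. So we may retract by $e$ and add it to the signature. Now every $c_x$ is absorbing.
Since $e$ is nonconstant on $B_L$, the new last set contains a tuple $r$ with $r_z\ne c_z$
for some $z$. Restricting variable $z$ to the value $r_z$ gives an unsatisfiable run of
smaller rank. This completes the proof. \qed

\section{Lower Bounds and the Classification}

\begin{theorem}[Pass classification]\label{thm:main}
Let $\Gamma$ be a core language on a finite domain.
\begin{enumerate}
\item $\Gamma$ is streamable in one pass if and only if it has an edge polymorphism.
\item If $\Gamma$ has a Hobby--McKenzie polymorphism, it is streamable in $O_q(1)$ passes.
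Otherwise it is not streamable in $O(n^{1-\varepsilon})$ passes for any $\varepsilon>0$.
\item If $\Gamma$ has a Taylor polymorphism, it is streamable in $O_q(n\log n)$ passes.
Otherwise, for every $k$, some finite $\Delta\subseteq\langle\Gamma\rangle$ requires
$ps=\Omega(n^k)$ for $p$ passes and $s$ bits.
\end{enumerate}
The upper bounds are deterministic, and the lower bounds hold for randomized bounded-error
algorithms.
\end{theorem}

\begin{proof}
The upper bounds in (ii) and (iii) are Theorems~\ref{thm:hm} and~\ref{thm:taylor}. For (i),
we use the representation theorem of~\cite{BIMMVW10}. With a $k$-edge term, $R\le B$ equals
$B$ if the two have the same projections onto fewer than $k$ variables and, for each $y$, the
same pairs $(r_y,r'_y)$ with $r_{[y-1]}=r'_{[y-1]}$. So $k$-density implies equality, and one
pass of the algorithm in Section~\ref{sec:runs} is correct.

For the lower bounds, we may use any finite set of nonempty subuniverses of powers of
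$A_\Gamma$, by the pinning gadget used in~\cite{BPSV26}. Each such relation is definable from
$\Gamma$ and constants. Replace each constant $a$ by a new global variable $y_a$, which gives
a relation in $\langle\Gamma\rangle$ with $q$ more coordinates. Choose a finite subset of
$\Gamma$ with the same endomorphisms, and impose $R(y_{a_1},\dots,y_{a_j})$ for every tuple of
each of its relations $R$. In any solution, $a\mapsto y_a$ is then an automorphism. Applying
its inverse gives a solution with $y_a=a$.

Fix $k$. In each reduction, an element $u\in[m]^k$ is represented by the variables
$v_{1,u_1},\dots,v_{k,u_k}$ in a \emph{layer} of $km$ variables.

\emph{No edge polymorphism.} Take $Z\subsetneq F$ from Fact~\ref{fact:div}(iii). Alice holds a
subset of $[m]^k$. For each of its elements, she applies $F^k\setminus(F\setminus Z)^k$ to the
representing variables. Bob fixes the variables representing his index to a value in
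$F\setminus Z$, and all others to a value in $Z$. The instance is unsatisfiable exactly when
his index is in her set. So one pass needs $\Omega(n^k)$ bits.

\emph{No Taylor polymorphism.} By Fact~\ref{fact:div}(i), we can simulate every Boolean
relation by its preimage. Require $\bigvee_{a\in[m]}v_{j,a}$ for each $j$, using clauses of
length three and $O(km)$ extra variables. Each player holds a subset of $[m]^k$, and adds the
clause $\bigvee_j\neg v_{j,u_j}$ for every $u$ outside it. The instance is satisfiable exactly
when the two sets intersect. So $ps=\Omega(m^k)=\Omega(n^k)$.

\emph{No Hobby--McKenzie polymorphism.} By Fact~\ref{fact:div}(ii), we can simulate every Horn
clause by its preimage. Let $0<\varepsilon<1$ and $p=O(n^{1-\varepsilon})$. Put $L=2p$ and
$m=\lfloor n^{\varepsilon/2}\rfloor$, and use layers $v^0,\dots,v^L$. For large $n$, these have
at most $n$ variables in total. We encode pointer chasing on $[m]^k$. Unit clauses make the
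starting point true in layer $0$. The player whose map $f$ is used in step $i$ adds
\[
v^{i-1}_{1,u_1}\wedge\dots\wedge v^{i-1}_{k,u_k}\ \longrightarrow\ v^i_{j,f(u)_j}
\qquad\text{for all }u\in[m]^k,\ j\in[k].
\]
In the least solution of these clauses, the true variables of layer $i$ represent exactly the
$i$th pointer. Add a negative clause in layer $L$ for each odd pointer. Satisfiability then
reveals the parity of the final pointer. For large $k$, Fact~\ref{fact:cc} gives
$s=\Omega(m^k/L^2)=\Omega(n^{\varepsilon k/2-2})$. Since $k$ is arbitrary, no single space
exponent suffices.
\end{proof}

\section{Conclusion and Open Questions}

The number of passes needed to remove the dependence on arity is determined by the edge,
Hobby--McKenzie, and Taylor conditions. Several quantitative questions remain.

\begin{itemize}
\item Can the space exponent in Theorem~\ref{thm:hm} be made independent of the domain size? In
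particular, does near-quadratic space suffice?
\item Can the algorithm of Theorem~\ref{thm:taylor} run in polynomial time and near-linear space
simultaneously?
\item For an individual relation, which parameter replaces non-redundancy when $p$ passes are
allowed?
\end{itemize}

\end{document}
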